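\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}\newcommand{\fg}{\mathfrak g}\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}\newcommand{\Ver}{\mathrm{Ver}}\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title[The torsion hypothesis for CM elliptic curves]{On the torsion hypothesis in the non-commutative Main Conjecture for CM elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
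\maketitle

Let $E/\Q$ be an elliptic curve of conductor $N_E$ with complex multiplication by $K$. Bouganis and Venjakob \cite[Theorem 2.12]{BV} deduced the non-commutative Main Conjecture of \cite{CFKSV} for $E$ from the torsion conjecture, which is open. Here we remove that hypothesis on a large part of the Iwasawa algebra of $F(E[p^\infty])/\Q$, for $F$ abelian over $K$. We prove the torsion conjecture, the existence of the $p$-adic $L$-function and the Main Conjecture unconditionally in every block whose conductor at a fixed finite set $\Sigma$ of primes exceeds a fixed power of the other data (Theorem \ref{main}). For instance, in the whole tower of ring class extensions of degree prime to $p$ unramified outside $\Sigma$, at most $(pN_E)^{A'}$ blocks are left out, where $A'$ depends only on $\Sigma$. In an arbitrary block we show that the three conjectures are equivalent, which contains the theorem of \cite{BV}. We do not prove the torsion conjecture for $\Q(E[p^\infty])$ itself.

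The main ingredient is a non-vanishing theorem modulo $p$ for the Katz measure and its cyclotomic derivative (Theorem \ref{key}), an analogue of theorems of Washington \cite{Wa} and Friedman \cite{Fr}. For twists of conductor a power of one prime, non-vanishing of the values is known for infinitely many twists \cite{H1,H2,Hs,He}, and in self-dual situations with root number $+1$ for all but finitely many \cite{Fi,BHTY}. In general the latter assertion is left open in \cite{H2}. Our theorem allows several primes, both root numbers and non-self-dual characters, and it is polynomially uniform in $p$, in the central character and in the remaining ramification.

\section{The Main Conjecture, block by block}

We assume that $E$ has complex multiplication by the maximal order $\cO_K$, of discriminant $-d_K$ and class number one, and that $p\geq5$ is a good ordinary prime. We fix embeddings of $\bar\Q$ into $\mathbb C$ and $\mathbb C_p$, and write $p=\fp\bar\fp$ with $\fp$ induced by the second one.

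Let $F/K$ be finite abelian of degree prime to $p$, with $F$ Galois over $\Q$. Put $F_\infty=F(E[p^\infty])$ and
\[\cG=G(F_\infty/\Q),\qquad \cH=G(F_\infty/\Q_{cyc}),\qquad G=G(F_\infty/K)=\Delta\times G_1 .\]
Here $G_1\cong\Z_p^2$ and $p\nmid|\Delta|$. We have $\cG=G\rtimes\langle\iota\rangle$ with $\iota$ complex conjugation, and we put $H_1=\cH\cap G_1$. Let $\cO$ be the ring of integers in the $p$-adic completion of the largest subfield $F_0$ of $F_\infty$ which is abelian over $\Q$ and unramified at $p$.

In $\Lambda=\cO[[\cG]]$ let $S$ be the set of $x$ with $\Lambda/\Lambda x$ finitely generated over $\cO[[\cH]]$, and let $S^*=\bigcup p^nS$. By \cite{CFKSV} these are Ore sets. The finitely generated $S^*$-torsion modules form a category $\mathfrak M_\cH(\cG)$, there is a boundary map $\partial:K_1(\Lambda_{S^*})\to K_0(\mathfrak M_\cH(\cG))$, and elements of $K_1(\Lambda_{S^*})$ have values at Artin representations $\rho$. For $x\in S$ the value is $\det\rho(x)$.

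By a \emph{block} we mean an orbit of characters $\chi$ of $\Delta$ under $\chi\mapsto\chi^p$ and $\chi\mapsto\chi^\iota$. Its idempotent $e\in\Z_p[\Delta]$ is central in $\Lambda$, so the conjectures split according to blocks. Let $X$ be the dual of the $p$-primary Selmer group of $E$ over $F_\infty$.

\begin{conj}[Torsion]\label{C1}
$eX\otimes\cO$ lies in $\mathfrak M_\cH(\cG)$.
\end{conj}

Let $\Omega_\pm$ be the N\'eron periods and write $1-a_pT+pT^2=(1-uT)(1-wT)$ with $u\in\Z_p^\times$. The Euler polynomials $P_p$ (formed with geometric Frobenius), the local constants $e_p$, the conductor exponents $f_p$ and the dimensions $d^\pm$ of the eigenspaces of $\iota$ are as in \cite[\S1]{BV}.

\begin{conj}[$p$-adic $L$-function]\label{C2}
There is $\cL\in K_1(e\Lambda_{S^*})$ whose value at each Artin representation $\rho$ with $\rho(e)=1$ is
\begin{equation}\label{interp}
\frac{L_{\{p\}}(E,\rho,1)}{\Omega_+^{d^+(\rho)}\Omega_-^{d^-(\rho)}}\,e_p(\check\rho)\,
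\frac{P_p(\check\rho,u^{-1})}{P_p(\rho,w^{-1})}\,u^{-f_p(\rho)} .
\end{equation}
\end{conj}

\begin{conj}[Main Conjecture]\label{C3}
Both conjectures above hold, and $\cL$ can be chosen with $\partial\cL=[eX\otimes\cO]$.
\end{conj}

The case $F=K$ is that of \cite{BV}. There the number \eqref{interp} is attached to $\check\rho$ rather than $\rho$; we shall see that this makes no difference.

\section{The CM-case}

Let $\F=\bar\F_p$ and $D=W(\F)$, with Frobenius $\varphi$. We identify a Hecke character $\epsilon$ of $K$ with the $p$-adic Galois character sending the arithmetic Artin symbol of $\fa$ to $\epsilon(\fa)$. Thus the character $\psi$ of $E$ gives the action on $T_\fp E$, and $\kappa=\psi\bar\psi$ is the cyclotomic character. Let $\omega_E$ and $\omega$ be their Teichm\"uller parts, and $\tau_K$ the quadratic character of $K/\Q$.

Let $\mathcal X$ be the Galois group of the maximal abelian $p$-extension of $F_\infty$ unramified outside $\fp$, and put $Y=\mathcal X(\psi^{-1})$.

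\begin{prop}[Coates, Perrin-Riou]\label{selmer}
We have $X\cong\Z_p[[\cG]]\otimes_{\Z_p[[G]]}Y$. The module $Y$ is $\Z_p[[G]]$-torsion and has no non-zero pseudo-null submodule.
\end{prop}

\begin{proof}
See \cite[IV.1]{dS}, \cite[Proposition 2.2]{BV}, \cite[Th\'eor\`eme 2.4]{PR} and \cite[\S5]{Ru}.
\end{proof}

Let $\Omega\cO_K$ be the N\'eron lattice of $E$. Let $\fg$ be an ideal prime to $p$, and $\epsilon$ a character of type $(a+1,-b)$, with $0\le b\le a$, of conductor dividing $\fg$. Put
\[L^{alg}_\fg(\epsilon)=a!\,\bigl(2\pi/\sqrt{d_K}\bigr)^b\,\Omega^{-a-b-1}L_\fg(\epsilon^{-1},0).\]

\begin{thm}[Katz, de Shalit]\label{katz}
There are $\Omega_p\in D^\times$, with $\varphi(\Omega_p)/\Omega_p\in\Z_p^\times$, and $D$-valued measures $\mu_\fg$ on $G(K(\fg p^\infty)/K)$ such that for all such $\epsilon$
\[\int\epsilon\,d\mu_\fg=\Omega_p^{a+b+1}\bigl(1-\epsilon(\fp)/p\bigr)\bigl(1-\epsilon(\bar\fp)^{-1}\bigr)L^{alg}_\fg(\epsilon).\]
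\end{thm}

\begin{proof}
See \cite{K1} and \cite[II.4.14]{dS}; the normalisation is that of \cite[\S3]{BDP}.
\end{proof}

Let $\theta$ be a character of $G_K$ of finite order prime to $p$, and $\fg$ the prime-to-$p$ part of its conductor. Let $\mu_\theta\in D[[G_1]]$ be the image of the twisted measure $\theta\mu_\fg$. Let $\mu\in D[[G]]$ have the components $\mu_\theta$, for $\theta\in\hat\Delta$.

\begin{thm}[Rubin, Yager; Gillard]\label{rubin}
The element $\mu$ generates the characteristic ideal of $\mathcal X$ in $D[[G]]$. No $\mu_\theta$ is divisible by $p$.
\end{thm}

\begin{proof}
See \cite[Theorem 4.1]{Ru} together with \cite[III.1]{dS}, and \cite{Gi}.
\end{proof}

Define $f_\theta\in D[[T]]$ by $f_\theta((1+p)^s-1)=\int\theta\,(\kappa/\omega)^s\,d\mu_\fg$, and put
\[\lambda(\theta)=\mathrm{ord}_{T=0}(f_\theta\bmod p)\in\{0,1,\dots,\infty\}.\]
By Weierstrass preparation, $D[[G_1]]/(\mu_\theta)$ is finitely generated over $D[[H_1]]$ exactly when $\lambda(\theta)<\infty$, and it then has rank $\lambda(\theta)$. As $\mathcal X$ is defined over $\Z_p$, Theorem \ref{rubin} gives
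\begin{equation}\label{frob}\lambda(\theta^p)=\lambda(\theta).\end{equation}

For a finite set $\Sigma$ of rational primes, write the norm of the conductor of $\theta$ as $N_\Sigma(\theta)N^\Sigma(\theta)$, where the first factor is supported on $\Sigma$ and the second is prime to $\Sigma$. Let $n(\theta)$ be the conductor of the Dirichlet character $\theta\circ\Ver$, that is, of $m\mapsto\theta(m\cO_K)$. The following result is proved in Section \ref{eis}.

\begin{thm}\label{key}
There is a constant $A_0$, depending only on $\Sigma$, with the following property. If
\[N_\Sigma(\theta)>\bigl(p\,N^\Sigma(\theta)\,n(\theta)\bigr)^{A_0},\]
then $\lambda(\theta)\le1$, and $\lambda(\theta)=0$ unless $\theta\circ\Ver=\omega\tau_K$.
\end{thm}

We turn to the $p$-adic $L$-function. Let $\mu_E$ be the twisted measure $\Omega_p^{-1}\psi\mu$; it generates the characteristic ideal of $Y$. We multiply it by a suitable element of $\Z_p^\times G$. Then \cite[II.4.14]{dS}, rewritten as in \cite[Lemma 2.4, Corollary 2.5]{BV}, gives for all $\phi$ of finite order
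\begin{equation}\label{finite}
\int_G\phi\,d\mu_E=\frac{L_{\{p\}}(\bar\psi\phi,1)}{\Omega}\,e_\fp(\bar\phi)\,
\frac{P_\fp(\bar\phi,u^{-1})}{P_\fp(\phi,w^{-1})}\,u^{-f_\fp(\phi)} .
\end{equation}
On the right $\phi$ is evaluated on geometric Frobenius elements, as in \eqref{interp}.

\begin{lem}\label{equiv}
We have $\varphi(\mu_E)=\sigma\mu_E$ for some $\sigma\in G$ which fixes $\mu_{p^\infty}$ and induces the Frobenius at $p$ on $F_0$.
\end{lem}

\begin{proof}
Take $\ff$ prime to $p$, divisible by the conductor of $\psi$, with $F_\infty\subset K(\ff p^\infty)$. Restriction and $(\psi,\bar\psi)$ identify $G(K(\ff p^\infty)/K)$ with $G(K(\ff)/K)\times(\Z_p^\times)^2$. Put $u'=\varphi(\Omega_p)/\Omega_p$ and $\sigma=(\mathrm{Frob}_\fp,u',u'^{-1})$.

For $\tau\in G(K(\ff)/K)$ put $m_\tau=\Omega_p^{-a-b-1}\int_\tau\psi^{a+1}\bar\psi^{-b}d\mu_\ff$. By Theorem \ref{katz} and Damerell's theorem \cite[II.3]{dS}, $m_\tau\in K(\ff)$ and $\tau'(m_\tau)=m_{\tau/\tau'}$. So $\varphi(\mu_\ff)$ and $\sigma\mu_\ff$ have the same moments on each coset, and are equal. The image of $\mu_\ff$ in $D[[G]]$ is $\mu$ times a product of Euler factors, which is a non-zero-divisor in $\Z_p[[G]]$. Hence $\varphi(\mu)=\sigma\mu$, and the lemma follows because $\psi(\sigma)=u'$.
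\end{proof}

\begin{prop}\label{Lfun}
There is $\cL_E\in\Lambda$ such that $\det\rho(\cL_E)$ equals \eqref{interp} for every Artin representation $\rho$ of $\cG$. It is a unit of $\Lambda$ times a generator $\mu'\in\cO[[G]]$ of the characteristic ideal of $Y\otimes\cO$.
\end{prop}

\begin{proof}
Let $r=[\cO:\Z_p]$. The largest subfield of $F_\infty$ abelian over $\Q$ is $F_0(\mu_{p^\infty})$, and $\sigma^r$ fixes it. Hence $\sigma^r=\tau/\tau^\iota$ with $\tau\in G$. There is $v\in D[[G]]^\times$ with $\varphi^r(v)=\tau v$. Indeed, by Lang's theorem the solutions in $(D/p^m)[G/U]^\times$, for $U$ open, form a non-empty finite set, and one passes to the limit. Now $\mu'=\mu_Ev^\iota/v$ is fixed by $\varphi^r$, so it lies in $\cO[[G]]$. As $v^\iota/v$ is a commutator in $D[[\cG]]^\times$, we have $\det\rho(\mu')=\det\rho(\mu_E)$.

The last number is the product of \eqref{finite} over the constituents $\phi$ of $\rho|_G$. A decomposition group at $\fp$ is one at $p$, and $L(E,\rho,s)=\prod L(\bar\psi\phi,s)$. So this product is \eqref{interp} with $\Omega^{\dim\rho}$ as period. By \cite[Lemma 2.10]{BV} the element
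\[\cL_\Omega=\frac{\Omega_+}{\Omega}\,\frac{1+\iota}2+\frac{\Omega_-}{\Omega}\,\frac{1-\iota}2\]
is a unit of $\Z_p[[\cG]]$, and we take $\cL_E=\cL_\Omega^{-1}\mu'$.
\end{proof}

By the functional equation \cite[II.6.4]{dS}, the involution $g\mapsto g^{-1}$ of $G$ takes $\mu'$ to a unit multiple of $\mu'^{\,\iota}$. Applying it exchanges $\rho$ and $\check\rho$ without changing the boundary. This gives the normalisation of \cite{BV}.

\begin{prop}\label{crit}
For any block, each of Conjectures \ref{C1}, \ref{C2} and \ref{C3} is equivalent to the condition that $\lambda(\omega_E\chi)<\infty$ for all $\chi$ in the block. When it holds, $eX$ is finitely generated over $\Z_p[[\cH]]$ and one can take $\cL=e\cL_E\in K_1(e\Lambda_S)$.
\end{prop}

\begin{proof}
Assume the condition. Modulo $p$ the $\chi$-component of $\mu'$ is a unit times $\mu_{\omega_E\chi}$. So $e\cO[[G]]/(\mu')$ is finitely generated over $\cO[[H_1]]$, and $e\cL_E$ is a unit of $e\Lambda_S$. By Proposition \ref{selmer}, $\mu'$ kills $Y\otimes\cO$, so $eY$ is finitely generated over $\Z_p[[H_1]]$. The ring $\cO[[G]]$ is a product of regular local rings and $\cO[[G]]_S$ is semi-local. The localisation sequence therefore shows that the class of an $S$-torsion $\cO[[G]]$-module is determined by its characteristic ideal. Inducing to $\cG$ gives $\partial(e\cL_E)=[eX\otimes\cO]$.

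Conversely, under Conjecture \ref{C1} an element of $S^*\cap\cO[[G]]$ kills $eY\otimes\cO$, so $e\mu'$ is a unit of $e\cO[[G]]_{S^*}$. The same holds under Conjecture \ref{C2}. Indeed, write the norm of $\cL$ in $e\cO[[G]]_{S^*}^\times$ as $x/y$ with $y\in S^*$. At a character $\phi$ of finite order with $y(\phi)\ne0$ its value is $\cL(\mathrm{Ind}\,\phi)$. Hence $x/y$ is a constant multiple of $e\mu'\mu'^{\,\iota}$. In both cases each component of $e\mu'$ divides that of some $p^ms$ with $s\in S$. It is prime to $p$ by Theorem \ref{rubin}, so it divides that of $s$, and the condition follows.
\end{proof}

We arrive at our main result. Put $Y_\chi=Y\otimes_{\Z_p[\Delta],\chi}\Z_p[\chi]$.

\begin{thm}\label{main}
For every finite set $\Sigma$ of primes there is a constant $A$, independent of $E$, $p$ and $F$, with the following property. Let $e$ be the block of a character $\chi$ of $\Delta$ with
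\begin{equation}\label{deep}
N_\Sigma(\chi)>\bigl(p\,N_E\,N^\Sigma(\chi)\,n(\chi)\bigr)^{A}.
\end{equation}
Then:
\begin{enumerate}
\item $eX$ is finitely generated over $\Z_p[[\cH]]$, so Conjecture \ref{C1} holds.
\item Conjectures \ref{C2} and \ref{C3} hold with $\cL=e\cL_E\in K_1(e\Lambda_S)$.
\item If $\chi\circ\Ver=1$ and $L(\bar\psi\chi,s)$ has root number $-1$, then $Y_\chi$ has rank one over $\Z_p[\chi][[H_1]]$. Otherwise $Y_\chi=0$.
\end{enumerate}
\end{thm}

\begin{proof}
Condition \eqref{deep} holds for all characters of the block. The conductor of $\omega_E$ has norm at most $pN_E$, and $\omega_E\circ\Ver=\omega\tau_K$. So for $A=3A_0+1$ Theorem \ref{key} applies to $\theta=\omega_E\chi$. It gives $\lambda(\theta)\le1$, and $\lambda(\theta)=0$ unless $\chi\circ\Ver=1$. Proposition \ref{crit} yields (1) and (2).

The rank of $Y_\chi$ is $\lambda(\theta)$, and $Y_\chi=0$ if $\lambda(\theta)=0$, since it is then killed by a unit. Suppose that $\chi\circ\Ver=1$, and let $f(T)$ be the cyclotomic restriction of the $\chi$-component of $\mu_E$. The functional equation \cite[II.6.4]{dS} reads $f(T)=\pm(1+T)^mf((1+T)^{-1}-1)$, where $m\in\Z_p$ and $\pm$ is the root number. Comparing leading terms modulo $p$, we see that this sign is $(-1)^{\lambda(\theta)}$.
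\end{proof}

\begin{cor}
Let $F$ lie in a ring class field whose conductor is supported on $\Sigma$. Then the three conjectures hold in all but at most $(pN_E)^{12A+6}$ blocks, however large $F$ is.
\end{cor}

\begin{proof}
Each $\chi$ is a ring class character times a character of $G(K(E[p])/K)$. So $N^\Sigma(\chi)\le p^2N_E$ and $n(\chi)\le pN_E$. If \eqref{deep} fails, the conductor of $\chi$ has norm at most $x=(pN_E)^{4A+2}$. There are at most $x^3$ such characters.
\end{proof}

The full torsion conjecture amounts to $\lambda(\theta)<\infty$ for every $\theta$. Our proof uses the many conjugates $\theta^{p^j}$ of a highly ramified character. The characters of $G(K(E[p])/K)$ have values in $\Z_p$, and for them it gives nothing.

\section{Eisenstein series at CM-points}\label{eis}

We now prove Theorem \ref{key}. The passage from a Galois orbit to a short sum is due to Washington and Sinnott \cite{Wa,Si}. The use of Eisenstein series follows Hida and Hsieh \cite{H1,Hs}, and the ramified ideal classes are separated off as in \cite{Va,H1}. For twists of $p$-power conductor, the cyclotomic derivative was studied through $q$-expansions by Burungale \cite{Bu}. The place of Hida's density theorem is taken by Theorem \ref{indep} of the appendix.

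Suppose that Theorem \ref{key} fails for $\Sigma$. Only nine fields $K$ occur, so for one of them there is a sequence of counterexamples $(p,\theta)$ with
\[\log N_\Sigma(\theta)\big/\log\bigl(pN^\Sigma(\theta)n(\theta)\bigr)\longrightarrow\infty .\]
All objects below depend on the member of the sequence. Assertions refer to all sufficiently late members, and we pass to subsequences freely. A quantity is \emph{small} if it is at most $N_\Sigma(\theta)^{o(1)}$.

Let $\fg$ be the prime-to-$p$ conductor of $\theta$. There is a Hecke character
\[\epsilon((\alpha))=\alpha^{a+1}\bar\alpha^{-b}\xi(\alpha)^{-1}\]
congruent to $\theta$ modulo $p$, with $\xi=\prod\xi_\ell$ primitive modulo $\fg$ and of order prime to $p$. Only the classes of $a,b$ modulo $p-1$ matter. We take $p<b<2p$ and $3p\le a<4p$, and put $k=a+1-b$.

For $\ell\in\Sigma$ let $m_\ell$ be minimal such that the $\ell$-part of $\fg$ divides $\ell^{m_\ell}$. We may assume that each $m_\ell/\log N_\Sigma(\theta)$ converges. Let $\Sigma_1\ne\emptyset$ be the set where the limit is positive. The part $\fg_0$ of $\fg$ prime to $\Sigma_1$ has small norm.

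Write $\cO_K=\Z+\Z\vartheta$ with $\mathrm{Im}\,\vartheta>0$. For $\ell\in\Sigma_1$ the restriction of $\xi_\ell$ to $\Z_\ell^\times$ has small conductor. Hence every prime above $\ell$ divides $\fg$, and
\begin{equation}\label{add}
\xi_\ell(1+x+y\vartheta)=\xi_\ell'(y)\qquad\bigl(v_\ell(x),v_\ell(y)\ge m_\ell/2\bigr)
\end{equation}
for an additive character $\xi'_\ell$ with kernel $\ell^{m_\ell}\Z_\ell$.

Put $R_0=2\,\#\bigl(\cO_K/p\,\fg_0\,n(\theta)\prod_{\Sigma_1}\ell^2\bigr)^\times$, and let $o$ be the order of $p$ modulo $R_0$. For $\ell\in\Sigma_1$ put $r_\ell=v_\ell(p^o-1)\geq2$. Then $\ell^{r_\ell}\le o\,p^{2\ell}$ is small. Let $R$ be the least common multiple of $R_0$ and the $\ell^{r_\ell}$, so that $v_\ell(R)=r_\ell$. Set
\[c=\prod_{\ell\in\Sigma_1}\ell^{m_\ell-r_\ell},\qquad M=d_K\,N\fg_0\prod_{\ell\in\Sigma_1}\ell^{r_\ell},\qquad \cO_c=\Z+\Z c\vartheta,\qquad C=\mathrm{Pic}(\cO_c).\]
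Small now means at most $c^{o(1)}$, and $M$ is small. Let $B_0\subset C$ be the group, of exponent dividing two, generated by the ramified primes of $K$ not dividing $c$.

\begin{lem}\label{group}
\begin{enumerate}
\item If $\eta$ is a power of $\theta^R$, then $\theta\eta=\theta^{p^j}$ for some $j$.
\item $\theta^R$ is a character of $C$. Its kernel $B$ has bounded order and contains $B_0$.
\item If, along a subsequence, a class in $B$ contains an invertible integral $\cO_c$-ideal of small norm, then it lies in $B_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The part of the order of $\theta$ prime to $\Sigma_1$ divides $R_0$, and $p^o$ generates $\prod_{\Sigma_1}(1+\ell^{r_\ell}\Z_\ell)$ topologically. So every integer congruent to $1$ modulo $R$ is a power of $p$ modulo the order of $\theta$.

(2) As an idele class character, $\theta^{R_0/2}$ is trivial on the ideles of $\Q$ and on the local units outside $\Sigma_1$. Hence $\theta^R$ is trivial on $K_v^\times$ for ramified $v\nmid c$. By \eqref{add} it is also trivial on $(\cO_c\otimes\Z_\ell)^\times$ for $\ell\mid c$. For such $\ell$ the order of $\xi_\ell$ is divisible by $\ell^{m_\ell-2}$. So $\theta^R$ has order at least $c\prod\ell^{-2}$, while $|C|\le c\prod(1+1/\ell)$.

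(3) Let $\fb$ be the ideal. Then $\fb^{|B|}$ is generated by an element of $\cO_c$ of small norm, which must lie in $\Z$. So the part of $\fb$ prime to $c$ equals its conjugate, and its class lies in $B_0$. Dividing by it, we may assume that $\fb$ is supported at $\Sigma_1$. A generator of $\fb$ at $\ell\in\Sigma_1$ has the form $x+yc\vartheta$, with norm congruent to $x^2$ modulo $c$. Thus $\ell^{v_\ell(x)}$ is small, and the generator is $x(1+y_\ell\vartheta)$ with $v_\ell(y_\ell)\ge m_\ell/2$. The class of $\fb$ is that of the idele $(1+y_\ell\vartheta)_\ell$. As it lies in $B$, we have $\prod\xi'_\ell(y_\ell)^R=1$. The factors have coprime orders, so each equals $1$. This means $v_\ell(y_\ell)\ge v_\ell(c)$, and the class is trivial.
\end{proof}

We may assume that $h=|B/B_0|$ is constant. Choose integral $\cO_K$-ideals $\fb_1=\cO_K,\fb_2,\dots,\fb_h$ prime to $pM$ representing $B/B_0$.

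Let $\epsilon_v$ be the components of $\epsilon$ at the finite places, normalised by $\prod_v\epsilon_v(\alpha)=\alpha^{a+1}\bar\alpha^{-b}$ for $\alpha\in K^\times$, and put $\epsilon_\ell=\prod_{v\mid\ell}\epsilon_v$. Let $\phi_v=\epsilon_v1_{\cO_v^\times}$ if $v\mid\fg$, and $\phi_v=1_{\cO_v}$ otherwise. With $\varpi_v$ a uniformiser, put
\[\Phi_v(x)=\phi_v(x)+\epsilon_v(\varpi_v)\phi_v(x/\varpi_v)\quad(v\mid d_K,\ v\nmid c),\qquad\Phi_v=\phi_v\quad\text{otherwise}.\]
Let $\Phi_\ell=1_{\cO_c\otimes\Z_\ell}\prod_{v\mid\ell}\Phi_v$ and $\Phi=\prod_\ell\Phi_\ell$. The key point is that, by \eqref{add}, $\Phi$ is a function on $\cO_c/M\cO_c$. Its level is small although $\fg$ is not.

A level structure on a lattice $\mathsf L\subset\mathbb C$ is an isomorphism $\mathsf L/M\mathsf L\cong\cO_c/M\cO_c$. It has \emph{type} $z\in(\Z/M)^\times$ if some oriented basis maps to $(z,c\vartheta)$. The types index the components of the modular curve $Y(M)$. Define
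\[g(\mathsf L)=\frac{a!}2\Bigl(\frac{\pi}{\mathrm{area}(\mathsf L)}\Bigr)^b\sum_{0\ne\alpha\in\mathsf L}\Phi(\alpha)\,\bar\alpha^{\,b}\alpha^{-a-1}.\]
This is the $b$-th Maass--Shimura derivative of the holomorphic Eisenstein series $\mathcal E=\frac12(k-1)!\sum\Phi(\alpha)\alpha^{-k}$. Replacing that derivative by $q\,d/dq$ gives a $p$-adic modular form of weight $a+b+1$ with the same values at ordinary CM-points \cite[\S2.6]{K2}. We call it $g$ as well.

Let $\mathbf e$ be the character $\exp(2\pi i\,\cdot)$ of $\mathbb A_f/\hat\Z=\Q/\Z$. By Poisson summation the $q$-expansion of $g$ on the component $z$ is
\begin{equation}\label{qexp}
(-1)^k\sum_{\delta\in M^{-1}\Z_{>0}}\ \sum_{y\ge1}\delta^ay^bq^{\delta y}\int_{\hat\Z}\Phi(zx+yc\vartheta)\,\mathbf e(\delta x)\,dx .
\end{equation}
For $s\in\{0,p-1\}$ let $g^{(s)}$ be the form attached in this way to $\epsilon\kappa^s$, so that $(a,b)$ becomes $(a+s,b-s)$. The two forms have the same weight. By \eqref{qexp} they are integral and congruent modulo $p$. Put
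\[g_0=g^{(0)},\qquad g_1=\bigl(g^{(p-1)}-g^{(0)}\bigr)/p .\]

For an integral ideal $\fa$ prime to $pM$ let $x_\fa$ be the lattice $\Omega(\fa\cap\cO_c)$ with its natural level structure, which has type $N\fa$. It is an elliptic curve with differential, obtained from $E$ by pull-back along an isogeny of degree prime to $p$. So the reductions $\bar x_\fa$ are ordinary and all have the same Hasse invariant. They lie on the Igusa curve $I/\F$ classifying elliptic curves with level structure and with a differential of that Hasse invariant. The $g_i$ reduce to regular functions $\bar g_i$ on $I$. Put $\gamma(\fa)=\epsilon(\fa)N\fa^{\,b}\in D^\times$.

\begin{lem}\label{rel}
Let $i\in\{0,1\}$. If $\lambda(\theta)>i$, then $\sum_{j=1}^h\gamma(\fb_j)\,\bar g_i(\bar x_{\fa\fb_j})=0$ in $\F$ for all $\fa$.
\end{lem}

\begin{proof}
Let $\fd$ run over the squarefree products of ramified primes not dividing $c$, and $\fn$ over the integral ideals prime to $\fg$. If $\fn\fa\fd$ is trivial in $C$, it has a generator $\alpha\in\fa\cap\cO_c$, unique up to sign. Therefore
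\[\sum_\fd\ \sum_{[\fn\fa\fd]=1}\epsilon(\fn)^{-1}=\frac{\epsilon(\fa)}2\sum_{0\neq\alpha\in\fa\cap\cO_c}\Phi(\alpha)\,\bar\alpha^{\,b}\alpha^{-a-1},\]
and similarly for $\epsilon\kappa^s$. The area of $\fa\cap\cO_c$ is $cN\fa\sqrt{d_K}/2$. It follows that $\zeta_s(\fa)=\gamma(\fa)g^{(s)}(x_\fa)$ is a function on $C/B_0$, and that for every character $\eta$ of $C/B$
\[\sum_{t\in C}\eta(t)\zeta_s(t)=2^mc^{s-b}L_\fg^{alg}(\epsilon\eta\kappa^s),\]
where $2^m$ is the number of ideals $\fd$.

The Euler factors in Theorem \ref{katz} are $1$ modulo $p^2$, since $a+s\geq b-s\ge2$. So modulo $p^2$ the right side is $Uc^sf((1+p)^s-1)$, where $U$ is a unit independent of $s$ and $f\in D[[T]]$ is congruent to $f_{\theta\eta}$ modulo $p$. Here $\theta\eta$ has the same conductor and the same $\lambda$ as $\theta$, by Lemma \ref{group}(1) and \eqref{frob}.

If $\lambda(\theta)>0$, then $p\mid f(0)$. If $\lambda(\theta)>1$, then also $p\mid f'(0)$, and so $c^{p-1}f((1+p)^{p-1}-1)\equiv f(0)$ modulo $p^2$. Thus $\sum_{[\fa]\in C}\eta(\fa)\gamma(\fa)\bar g_i(\bar x_\fa)=0$ for all $\eta$. As $|C/B|$ is prime to $p$, the sum of $\gamma\bar g_i$ over each coset of $B$ vanishes. It remains to divide by $|B_0|\gamma(\fa)$.
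\end{proof}

\begin{lem}\label{degree}
The functions $j$, $\bar g_0$ and $\bar g_1$ have small degree on $I$.
\end{lem}

\begin{proof}
The degree of $j$ is at most $pM^4$. The two series $\mathcal E$ have weight less than $5p\le p^2$, so $p^2\mathcal E$ is integral by von Staudt's theorem. For an integral classical form $f$ of weight $k'$, the form $q\,df/dq-k'E_2f/12$ is classical and integral. Modulo $p^4$ the series $E_2$ is a classical form of weight $2+2p^3(p-1)$, by \cite{CK} applied to the discriminant function, and $E_{p-1}^{p^3}\equiv1$. By induction, $p^2g^{(s)}E_{p-1}^{2bp^3}$ is congruent modulo $p^4$ to a classical form of the same weight. So $\bar g_0$ and $\bar g_1$ are given by classical forms modulo $p$ of weight $O(p^5)$, and have degree $O(p^6M^4)$.
\end{proof}

\begin{lem}\label{nonzero}
There are $i\in\{0,1\}$ and $z$ with $\tau_K(z)=1$ such that $\bar g_i$ is not zero on the component $z$. One can take $i=0$ unless $\theta\circ\Ver=\omega\tau_K$.
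\end{lem}

\begin{proof}
Substitute $yx/z$ for $x$ in \eqref{qexp}. We have $y^k=\prod_\ell\epsilon_\ell(y)$, and $\Phi_\ell(t\alpha)=\epsilon_\ell(t)\Phi_\ell(\alpha)$ for $t\in\Z_\ell^\times$. Hence the coefficient of $q^\beta$ is $(-1)^k\beta^a\prod_\ell W_\ell(\beta/z)$, where $z$ is lifted to $\hat\Z^\times$ and
\[W_\ell(\beta)=\sum_{j\ge0}\int_{\Q_\ell}\epsilon_\ell(\ell)^{-j}\,\Phi_\ell\bigl(\ell^j(x+c\vartheta)\bigr)\,\mathbf e(\beta x)\,dx .\]
The sum is locally finite on $\Q_\ell^\times$. For $\ell\nmid M$ we get $W_\ell(\beta)=\sum_{j=0}^{v_\ell(\beta)}(\ell/\epsilon((\ell)))^j$.

We claim that for each $\ell\mid M$ some value $W_\ell(\beta_\ell)$ is a unit. If $\ell\nmid N\fg$, then $\ell$ is ramified and $\Phi_\ell=1_{\cO_v}+\epsilon(v)1_{v}$. At $\beta=1/\ell$ only $j=0$ contributes, and the value is $\epsilon(v)/\ell$ times a root of unity.

If $\ell\mid N\fg$, then $\Phi_\ell$ vanishes near $0$, so the sum
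\[\Psi(x)=\sum_{j\geq0}\epsilon_\ell(\ell)^{-j}\Phi_\ell\bigl(\ell^j(x+c\vartheta)\bigr)\]
is locally finite. Suppose that $W_\ell\equiv0$ modulo $p$. A Schwartz function with integral zero has Fourier transform supported away from $0$. By Parseval's formula, which involves only denominators prime to $p$, the function $\Psi$ is orthogonal modulo $p$ to all such functions with values in $D$. So $\Psi$ is constant modulo $p$. For $x=\ell^{-j}$ with $j$ large, $\Psi(x)$ is a unit. If $\ell\mid c$, this contradicts $\Psi(0)=0$. If $\ell\nmid c$ is split, take $v\mid\ell$ dividing $\fg$ and $x\in\Z_\ell$ with $x+c\vartheta\in v$; again $\Psi(x)=0$. If $\ell\nmid c$ is inert or ramified, then $\Psi(x)=\epsilon_\ell(x+c\vartheta)$. Taking $x$ large shows that the constant is $1$ and that $\epsilon_\ell\equiv1$ on $\Q_\ell^\times$, hence on all of $K_v^\times$. This is impossible, as $\xi_\ell\ne1$ has order prime to $p$. The claim is proved.

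Write $(\beta_\ell)_{\ell\mid M}=\beta_0t$, with $\beta_0>0$ rational and supported at $M$, and $t\in\prod_{\ell\mid M}\Z_\ell^\times$. For a prime $\ell_0\nmid pM$ with $\tau_K(\ell_0)=\tau_K(t)$ put $z=\ell_0/t$. On this component the coefficient of $q^{\beta_0\ell_0}$ in $g^{(s)}$ is
\[U_s\bigl(1+\ell_0^{1-2s}/\epsilon((\ell_0))\bigr),\]
with units $U_{p-1}\equiv U_0$ modulo $p$. If this is a unit for $s=0$ and some $\ell_0$, we take $i=0$. Otherwise $\omega/(\theta\circ\Ver)$ equals $-1$ on a whole coset of $\ker\tau_K$, so it equals $\tau_K$. In that case choose $\ell_0$ with $\ell_0^{p-1}\not\equiv1$ modulo $p^2$. The coefficient of $g_1$ is then congruent to $-U_0(\ell_0^{2-2p}-1)/p$, which is a unit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Take $i$ and $z$ as in Lemma \ref{nonzero}. Since $\theta$ is a counterexample, $\lambda(\theta)>i$. Let $I_z$ be the part of $I$ over the component $z$. The function $\bar g_i^{\,p-1}$ descends to that component, is non-zero and vanishes at a cusp. So $\bar g_i$ is non-constant on every component of $I_z$.

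Let $P_1(J,V)$ be the equation of the image of $I_z$ under $(j,\bar g_i)$. For $2\le m\le h$ let $P_m$ be the equation of the image of $I$ under $(j,\gamma(\fb_m)\bar g_i)$. These have small degree by Lemma \ref{degree}. Let $C'\subset C$ be the set of classes of ideals $\fa$ with $N\fa\equiv z$ modulo $M$. It is non-empty because $\tau_K(z)=1$, and so it is a coset of a subgroup of index at most $M$. It is stable under the primes of $K$ above any prime $l\equiv1$ modulo $M$, $l\neq p$; such an $l$ is split.

With $b_m=[\fb_m]$, Lemma \ref{group}(3) supplies the remaining hypothesis of Theorem \ref{indep}. But by Lemma \ref{rel} the system in that theorem is soluble for every $t\in C'$. This is a contradiction.
\end{proof}

\section{Appendix: Linear relations at CM-points modulo $p$}

Let $K$ be a fixed imaginary quadratic field, $p\ge5$ a split prime, $c$ prime to $p$ and $C=\mathrm{Pic}(\cO_c)$. For $t\in C$ let $j(t)\in\F$ be the reduction of its $j$-invariant. By Deuring's theory \cite[Chapters 10, 13]{La}, reduction preserves the homomorphisms between these curves. Hence the $j(t)$ are distinct, and an isogeny of degree $N$ between the curves $j(t)$ and $j(t')$ gives an invertible integral ideal of norm $N$ in the class $t/t'$. Moreover Frobenius acts on the $j(t)$ by a translation of $C$.

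We consider sequences of such data with $c\to\infty$, and again call a quantity small if it is at most $c^{o(1)}$. Note that $|C|=c^{1+o(1)}$.

\begin{thm}\label{indep}
Fix $h\ge1$. Suppose given, for each member of the sequence, an integer $M\geq1$, a non-empty set $C'\subset C$, classes $b_1,\dots,b_h\in C$ and non-zero $P_1,\dots,P_h\in\F[J,V]$ such that
\begin{enumerate}
\item $p$, $M$, $|C|/|C'|$ and the $\deg P_i$ are small;
\item for $i\ne i'$ there is no subsequence along which $b_i/b_{i'}$ contains an invertible integral ideal of small norm;
\item for each prime $l>p$ with $l\equiv1$ modulo $M$, the set $C'$ is stable under the class of an invertible integral ideal of norm $l$;
\item $P_1$ has no non-constant factor in $\F[V]$.
\end{enumerate}
Then for all sufficiently late members there is $t\in C'$ for which the system
\[P_i(j(tb_i),v_i)=0\quad(1\le i\le h),\qquad v_1+\dots+v_h=0\]
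has no solution in $\F^h$.
\end{thm}

Playing B\'ezout's theorem against monodromy is Edixhoven's method for the Andr\'e--Oort conjecture; see \cite{ER} for characteristic $p$. We need it with polynomial bounds.

Let $E_J$ be an elliptic curve over $\F_p(J)$ with invariant $J$ and good reduction outside $0,1728,\infty$. Let $\Psi_N$ be the modular polynomial. By Igusa \cite{Ig}, the Galois group of $E_J[l]$ over $\F(J)$ is $\SL_2(\F_l)$ for primes $l\geq5$ other than $p$, and $\Psi_N$ is irreducible over $\F$ for $p\nmid N$. A power of $\SL_2(\F_l)$ is generated by elements of order $l$, so it has no proper subgroup of index less than $l$.

\begin{lem}\label{FM}
Let $Z'\subset\mathbb A^2$ be a geometrically irreducible curve of degree at most $d$ over $\F_{Q_0}$, where $p\le d$ and $\log Q_0\le d$. Assume that both coordinates $j_1,j_2$ are non-constant. Then one of the following holds.
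\begin{enumerate}
\item At every point of $Z'$ the two elliptic curves are linked by an isogeny of degree at most $d^2$.
\item For all but $O(d)$ primes $l>d$, the Galois group of $E_{j_1}[l]\times E_{j_2}[l]$ over $\F(Z')$ is $\SL_2(\F_l)^2$. The implied constant is absolute.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $E_{j_1}$ and $E_{j_2}$ are geometrically isogenous. After exchanging them if necessary, $\Psi_N(j_1^{p^m},j_2)=0$ with $p\nmid N$. By Igusa's theorem $N\le[\F(j_1,j_2):\F(j_1)]\le d$. As $\Psi_N$ is symmetric, $j_1^{p^m}$ and $j_2$ have the same degree on $Z'$, so $p^m\le d$. This is case (1).

Now suppose that they are not isogenous. Let $U$ be the smooth locus of $Z'$ with the points where some $j_i\in\{0,1728\}$ removed. Its Euler characteristic is $O(d^2)$. Let $\mathcal A_i$ be the sheaf of trace zero endomorphisms of the rational $2$-adic Tate module of $E_{j_i}$. It is pure of weight zero, geometrically irreducible, and tame because $p\ge5$. A geometric isomorphism $\mathcal A_1\cong\mathcal A_2$ has a unique multiple respecting the Lie bracket, and that multiple commutes with Frobenius. The Tate modules would then differ by a character of order at most two, and the curves would be isogenous by the Tate conjecture over function fields \cite{Za}. So there is no such isomorphism.

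For $Q$ a power of $Q_0$ and $x\in U(\F_Q)$, the trace of Frobenius on $\mathcal A_i$ is $t_i(x)=a_i(x)^2/Q-1$, where $a_i(x)\in\Z$ is the usual trace. Deligne's bound \cite{De} gives
\[\sum_{x\in U(\F_Q)}t_1(x)\bigl(t_1(x)-t_2(x)\bigr)=Q+O(d^2\sqrt Q).\]
So there are $Q$ with $\log Q=O(d)$ and $x\in U(\F_Q)$ with $a_1(x)^2\ne a_2(x)^2$.

For $l>d$ the Galois group in (2) maps onto each factor. If it is a proper subgroup, Goursat's lemma shows that its image in $\mathrm{PSL}_2(\F_l)^2$ is the graph of conjugation by an element of $\mathrm{PGL}_2(\F_l)$. The Frobenius at $x$ normalises this graph, so its two components are conjugate in $\mathrm{PGL}_2(\F_l)$. Hence $l$ divides $a_1(x)^2-a_2(x)^2$. This is a non-zero integer of absolute value at most $4Q$, so it has $O(d)$ prime factors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{indep}]
Suppose that along a subsequence the system is soluble for all $t\in C'$. Put $\Xi=\{(j(tb_i))_i:t\in C'\}\subset\mathbb A^h$. Call a sequence of irreducible subvarieties $Z\subset\mathbb A^h$ \emph{rich} if $\deg Z$ and $|\Xi|/|Z\cap\Xi|$ are small. For example $\mathbb A^h$ is rich. Among the rich sequences of constant dimension, along all subsequences, choose one of least dimension. Each coordinate $j_i$ is injective on $\Xi$, hence non-constant on $Z$. Put $\cK=\F(Z)$.

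Suppose that the closure $Z'$ of the projection of $Z$ to two coordinates $j_i,j_{i'}$ is a curve. It contains at least $n=|Z\cap\Xi|$ points of the set $\{(j(tb_i),j(tb_{i'})):t\in C\}$, which has $|C|$ elements and is stable under Frobenius. Any $s$ distinct conjugates of $Z'$ contain at least $sn-s^2(\deg Z)^2$ of these points. For the small number $s=\lceil2|C|/n\rceil$ this exceeds $|C|$. So $Z'$ has a small number of conjugates, and it is defined over a field $\F_{Q_0}$ with $\log Q_0$ small.

Choose a small $d\geq\log c$ bounding $p$, $M$, $\deg Z$, the $\deg P_i$ and all these $\log Q_0$. Case (1) of Lemma \ref{FM} is excluded by hypothesis (2), so case (2) holds for each $Z'$. We use Linnik's theorem in its quantitative form \cite[Corollary 18.8]{IK}. It shows that for a constant $L$ depending on $h$ there are more than $d^2$ primes $l\equiv1$ modulo $M$ with $d^h<l\le d^L$. Choose one which is not exceptional for any $Z'$. It is small.

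The algebraic closure in $\cK$ of $\F(j_i)$ or of $\F(j_i,j_{i'})$ has degree at most $\deg Z<l$ over that field. So over $\cK$ the Galois group of $\prod E_{j_i}[l]$ maps onto each factor $\SL_2(\F_l)$ and onto each pair of factors. For algebraically independent $j_i,j_{i'}$ this follows from Igusa's theorem, and otherwise from the choice of $l$. By \cite[Lemma 5.2.2]{Ri} the group is $\SL_2(\F_l)^h$.

Now let $W\subset Z\times\mathbb A^{2h}$ be defined by
\[\Psi_l(j_i,j_i')=0,\qquad P_i(j_i',v_i)=0\quad(1\le i\le h),\qquad v_1+\dots+v_h=0 .\]
Translating $t$ by an ideal of norm $l$ as in (3), we see that the projection of $W$ to $Z$ contains $Z\cap\Xi$. By B\'ezout's inequality the sum of the degrees of the components of $W$ is small. So the closure of the projection of some component is rich, and by minimality it is $Z$. The equations therefore have a solution in an extension of $\cK$.

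Put $\cK'=\cK(j_2',\dots,j_h')$. The $j_i'$ are transcendental over $\F$, so each $v_i$ has degree at most $d$ over $\F(j_i')$. Hence $v_1=-\sum_{i\ge2}v_i$ has degree at most $d^{h-1}$ over $\cK'$. By (4), $P_1(J,v_1)$ is a non-zero polynomial in $J$. So $j_1'$ has degree at most $d^h<l$ over $\cK'$.

On the other hand, $\cK'$ lies in the field generated over $\cK$ by the $E_{j_i}[l]$ with $i\ge2$. So the Galois group over $\cK'$ permutes the $l+1$ subgroups of order $l$ of $E_{j_1}$ transitively. The quotients have distinct invariants, because $\mathrm{End}(E_{j_1})=\Z$. Thus $j_1'$ has degree $l+1$ over $\cK'$, a contradiction.
\end{proof}

\end{document}
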